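\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\begin{document}

\noindent
{\bf \Large Ginibre statistics and the localization threshold for\\ non-Hermitian band matrices}

\begin{quote}\small
A duality formula is obtained for the eigenvalue correlation functions of $N\times N$ complex Gaussian
matrices whose variance has a block band structure of width $W$. It is used to prove that at every point of the
bulk all correlation functions converge to those of the complex Ginibre ensemble whenever $W/\sqrt N\to\infty$.
This condition is also shown to be necessary and sufficient for a typical eigenvector to be
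spread uniformly over the blocks. When $W/\sqrt N\to0$ a typical eigenvector is concentrated on an
interval of length $o(N)$.
\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
In May's model of a large ecosystem \cite{Ma}, small departures from equilibrium evolve according to a
random matrix with independent entries, and any species may interact with any other. Suppose instead that the
system is made up of $L$ patches along a line, with $W$ components in each, and that only nearby patches interact.
The matrix, of size $N=LW$, is then a non-Hermitian band matrix. One would like to know how large $W$ must be
for its spectrum and eigenvectors to behave as if there were no spatial structure.

The point of comparison is the complex Ginibre ensemble \cite{Gi}, which has independent complex Gaussian entries of variance
$1/N$. For $|z|<1$ its $k$-point correlation function satisfies
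\begin{equation}\label{gin}
N^{-k}\rho_{(k)}\Big(z+\frac{\zeta_1}{\sqrt N},\dots,z+\frac{\zeta_k}{\sqrt N}\Big)\longrightarrow
\det\Big[\frac1\pi e^{\zeta_i\bar\zeta_j-|\zeta_i|^2/2-|\zeta_j|^2/2}\Big]_{i,j=1}^k .
\end{equation}
This limit is now known to be universal for matrices with independent, identically distributed entries
\cite{TV,MO,Os,DY}.

For Hermitian band matrices a transition at $W\sim\sqrt N$, from localized eigenvectors to extended eigenvectors
and mean field statistics, was predicted in \cite{CMI,FM}. Proofs took some thirty years. The extended side
was established in \cite{SS21} for the two-point function of a Gaussian block model, and then in \cite{YY,ER} for
$W\ge N^{1/2+c}$. The localized side was approached in \cite{Sc,CPSS,CS} and reached in \cite{Dr}.

Less is known without Hermitian symmetry, where even the circular law for $W=o(N)$ is recent \cite{JJLO,Ha}.
The work closest to ours is that of M.~and T.~Shcherbina \cite{SS25}. For a class of Gaussian non-Hermitian band
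matrices they show that $\langle|\det(X-z_1)\det(X-z_2)|^2\rangle$, with $z_1-z_2$ of order $N^{-1/2}$, has the Ginibre form for
$W\gg\sqrt N$ and factorizes for $1\ll W\ll\sqrt N$. This points to a transition at $\sqrt N$, but such averages do not
determine the statistics of the eigenvalues. The same obstacle is met by Forrester and Rains \cite{FR}. They
give duality formulas for moments of the characteristic polynomial in Ginibre ensembles with a general variance,
while the identity relating the second moment to the eigenvalue density holds only when the variance is the identity.

Our aim is to find what replaces that identity for a block band variance, and to use it to prove (\ref{gin})
down to the predicted threshold. Fix $R\ge1$ and $c_0>0$. Let $L,W\ge2$, and let $s=[s_{xy}]$ be any symmetric
$L\times L$ matrix with non-negative entries such that
\begin{equation}\label{s}
\sum_y s_{xy}=1,\qquad s_{xy}=0\ \ (|x-y|>R),\qquad s_{xy}\ge c_0\ \ (|x-y|\le1).
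\end{equation}
Let $X$ consist of $L\times L$ blocks of size $W\times W$. Its entries are independent centred complex Gaussians, with variance
$s_{xy}/W$ in block $(x,y)$. The basic example is block tridiagonal, with $s_{x,x\pm1}=1/3$.

\begin{thm}\label{t1}
If $W/\sqrt N\to\infty$, then (\ref{gin}) holds for the eigenvalues of $X$ for every $k$. The convergence is uniform for $z$ in
compact subsets of the open unit disk and for bounded $\zeta_1,\dots,\zeta_k$.
\end{thm}

We are not aware of an earlier proof of (\ref{gin}) for band matrices with $W=o(N)$. The second result shows that
a transition does occur at $\sqrt N$. Choose an eigenvalue of $X$ uniformly at random, and let
$v=(v_1,\dots,v_L)$, $v_x\in\C^W$, be a corresponding unit right eigenvector. Its spatial spread is measured by
\[
{\rm var}(v)=\sum_x|v_x|^2(x/L)^2-\Big(\sum_x|v_x|^2\,x/L\Big)^2 .
\]

\begin{thm}\label{t2}
(i) If $W/\sqrt N\to\infty$, then $\max_x\big|L|v_x|^2-1\big|\to0$ in probability.

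(ii) There is $C=C(R,c_0)$ such that for all $W$ and $L$ one has $\langle{\rm var}(v)\rangle\le CW/\sqrt N$, and
$\log(|v_L|^2/|v_1|^2)$ has a density bounded by $CW/\sqrt N$.
\end{thm}

Thus the conclusion of (i) holds only if $W/\sqrt N\to\infty$. As $L\to\infty$, ${\rm var}(v)$ tends to $1/12$ for $W\gg\sqrt N$ and
to $0$ for $W\ll\sqrt N$. We do not prove the Poisson statistics expected in the latter regime, and
the method relies on the entries being complex Gaussian and on the block structure.

In \S2 the correlation functions are written as averages of characteristic polynomials, and in \S3 a duality
identity reduces these to integrals over $O(L)$ matrices of size $k\times k$. Near the saddle point these matrices perform
random walks along the chain, with steps of variance of order $1/W$. This is the origin of the condition $L\ll W$.
The asymptotic analysis occupies \S\S4--7, and \S8 concerns eigenvectors.

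Throughout, $|\cdot|$ is the Euclidean norm of a vector, a matrix, or a family of matrices. The operator norm is $\|\cdot\|$ and
the trace norm is $\|\cdot\|_1$. Lebesgue measures on spaces of matrices are those defined by $|\cdot|$, and $\Delta$ is the Vandermonde
product.

\section{Correlation functions as matrix averages}
Fix $k<W$. For an $N\times k$ matrix $V$, with $W\times k$ blocks $V_x$ of full rank, put
\[
\Sigma_x=\bigoplus_y s_{xy}I_W,\qquad P_x=V_x^*V_x,\qquad \Gamma_x=V^*\Sigma_xV=\sum_ys_{xy}P_y .
\]
Let $T$ be a $k\times k$ matrix with eigenvalues $z_1,\dots,z_k$. If $XV=VT$, then $X$ induces a map $X'$ on
$\C^N/{\rm range}\,V$. Define
\begin{align}
F&=\Big\langle\prod_{j=1}^k|\det(X'-z_j)|^2\ \Big|\ XV=VT\Big\rangle,\label{F}\\
S&=\sum_x\big(\log\det\Gamma_x-\log\det P_x+\Tr\Gamma_x^{-1}T^*P_xT\big).\label{S}
\end{align}
The law of $X$ is invariant under conjugation by block diagonal unitary matrices, so $F$ depends on $V$ only through
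the $P_x$. We also set
\[
\gamma_k(m)=\int_{P>0}e^{-\Tr P}(\det P)^{m-k}dP,\qquad \mathcal V_k=\pi^{k^2}/\gamma_k(k).
\]
The image of Lebesgue measure on $\C^{m\times k}$ under $Y\mapsto Y^*Y$ is
$\pi^{mk}\gamma_k(m)^{-1}(\det P)^{m-k}dP$.

Following an idea of \cite{EKS,DS}, we count eigenvalues by counting invariant subspaces.

\begin{prop}\label{p1}
Let $Z={\rm diag}(z_1,\dots,z_k)$, let $T=Z+T^+$ with $T^+$ strictly upper triangular, and let $P_1=I$. Then
\begin{equation}\label{KR}
\rho_{(k)}(z_1,\dots,z_k)=\frac{\pi^{k(k-1)/2}|\Delta(Z)|^2}{\mathcal V_k\prod_{j<k}j!}
\Big(\frac{W^{kW}}{\gamma_k(W)}\Big)^L\int dT^+\int\prod_{x=2}^L\frac{dP_x}{(\det P_x)^k}\,e^{-WS}F .
\end{equation}
For $k=1$, omitting the integrations gives $N$ times the joint distribution of a uniformly chosen eigenvalue and the ratios
$P_x=|v_x|^2/|v_1|^2$.
\end{prop}

\begin{proof}
We first check that almost surely the spectrum is simple and, for each $x$ and each invariant subspace ${\rm range}\,V$ of dimension $k$,
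the first $k$ rows of $V_x$ are independent. Failure is a Zariski closed condition on $X$, so one example for each $x$ suffices.
Consider the path through all $N$ indices which starts with the first $k$ indices of block $x$, visits one index in each
of the blocks $x-1,\dots,1$, and then sweeps through the remaining indices from left to right. Its adjacency matrix is in the support of $X$.
It is a Jacobi matrix, so its spectrum is simple, and the minor in question is a non-zero multiple of a Vandermonde determinant.

Sets of $k$ eigenvalues therefore correspond to zeros of the Gaussian field $(Y,T)\mapsto XV-VT$, where $V=\binom IY$.
The complex Jacobian at a zero is $\pm\prod_j\det(X'-z_j)$. The rows of $XV$ are independent, with covariance $\Gamma_x/W$ in block $x$.
Hence the density of $XV$ at $VT$ is
\begin{equation}\label{dens}
p_V(VT)=\prod_x(W/\pi)^{kW}(\det\Gamma_x)^{-W}e^{-W\Tr\Gamma_x^{-1}T^*P_xT}.
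\end{equation}
For a symmetric function $f\ge0$ of the $z_j$, the Kac--Rice formula \cite[Ch.~6]{AW} gives
\[
\frac1{k!}\int f\rho_{(k)}=\int\Phi(V)\,dY,\qquad \Phi(V)=\int p_V(VT)Ff\,dT .
\]
A general $V$ is $\binom IYg$ with $g\in GL_k(\C)$. One has $dV=|\det g|^{2(N-k)}dY\,dg$ and
$\Phi(Vg)=|\det g|^{-2N}\Phi(V)$. Since $\int\delta(V_1^*V_1-I)|\det g|^{-2k}dg=\mathcal V_k$, it follows that
\[
\int\Phi\,dY=\mathcal V_k^{-1}\int\delta(P_1-I)\Phi(V)\,dV .
\]
Now pass from each $V_x$ to $P_x$. The integrand is invariant under simultaneous unitary conjugation of $T$ and the $P_x$. We may therefore put
$T$ in Schur form, which replaces $dT$ by
$\pi^{k(k-1)/2}(\prod_{j\le k}j!)^{-1}|\Delta(Z)|^2dZ\,dT^+$. This gives (\ref{KR}). For $k=1$ the same calculation applies
when $f$ also depends on the ratios $P_x/P_1$.
\end{proof}

In the case of a single block and $k=1$, (\ref{KR}) is the identity discussed in \cite[\S5]{FR}.

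\section{Duality identities}
Formulas which exchange the size of the matrix with the number of characteristic polynomials appear in
\cite{NK,FK,FR,Gr,LZ}. We need the following variant, whose proof is the standard one.

\begin{prop}\label{p2}
Let $G_x$ be rectangular matrices and $Q_x$ be $k\times k$ matrices, all with independent complex Gaussian entries of variance $1/W$.
Let $Y=\sum_xB_xG_xB'_x$ be square, with $B_x,B'_x$ fixed. For fixed $D_1,\dots,D_k$,
\[
\Big\langle\prod_{j=1}^k|\det(D_j+Y)|^2\Big\rangle_G=
\bigg\langle\det\begin{pmatrix}\sum_xQ_x\otimes B_xB_x^*&\bigoplus_jD_j\\-\bigoplus_jD_j^*&\sum_xQ_x^*\otimes B_x'^*B'_x\end{pmatrix}\bigg\rangle_Q .
\]
\end{prop}

\begin{proof}
Write the product as the Grassmann integral of $\exp\sum_j\big(\bar\psi_j(D_j+Y)\psi_j+\bar\phi_j(D_j+Y)^*\phi_j\big)$.
Put $\alpha^x_{ij}=\bar\psi_iB_xB_x^*\phi_j$ and $\beta^x_{ji}=\bar\phi_jB_x'^*B'_x\psi_i$. The factor containing $Y$ has average
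\[
\exp\Big(-\frac1W\sum_{x,i,j}\alpha^x_{ij}\beta^x_{ji}\Big)
=\Big\langle\exp\sum_{x,i,j}\big((Q_x)_{ij}\alpha^x_{ij}-(Q_x^*)_{ji}\beta^x_{ji}\big)\Big\rangle_Q .
\]
The Grassmann integral is again a determinant. Interchange its two block columns and change the sign of its second block row.
The two signs so introduced cancel.
\end{proof}

To apply this to $F$ we parametrize the $P_x$ by their increments. Define Hermitian matrices $\xi_1,\dots,\xi_{L-1}$ by
\[
P_x=r_x^*r_x,\qquad r_1=I,\qquad r_{x+1}=e^{\xi_x/2}r_x,
\]
and put
\[
r_{yx}=r_yr_x^{-1},\qquad T_x=r_xTr_x^{-1},\qquad g_x=\sum_ys_{xy}r_{yx}^*r_{yx}\ \ge c_0 .
\]
Then $\Gamma_x=r_x^*g_xr_x$, so that
\begin{equation}\label{S2}
S=\sum_x\big(\log\det g_x+\Tr T_xg_x^{-1}T_x^*\big).
\end{equation}
We may take $V_x=\binom{r_x}0$. Let $\mathcal H=(\C^k)^L$ be spanned by the first $k$ coordinates of each block. Define
$\partial:\mathcal H\to(\C^k)^{L-1}$ by
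\[
(\partial f)_x=f_{x+1}-e^{\xi_x/2}f_x .
\]
This map is onto, and its kernel is the range of $V$. So there are unique matrices $E$ and $C_x$ with
\begin{equation}\label{EC}
(I+E\partial)_{xy}=s_{xy}g_x^{-1}r_{yx}^*,\qquad
(\partial^*C_x\partial)_{yy'}=s_{xy}\delta_{yy'}-s_{xy}s_{xy'}r_{yx}g_x^{-1}r_{y'x}^* .
\end{equation}
Indeed, the first right hand side fixes the range of $V$, and the second is Hermitian and annihilates it. By using the right inverse of $\partial$
whose values vanish at site $x$, one sees that $C_x$ and block row $x$ of $E$ are supported within distance $R$ of $x$. They are analytic functions of
the $\xi_y$ with $|y-x|\le R$.

We write $\hat T=\bigoplus_{x=1}^LT_x$ and $\hat T_+=\bigoplus_{x=1}^{L-1}T_{x+1}$, and similarly for other families. Note that
$\partial\hat T=\hat T_+\partial$. From now on each index $x$ carries the space $\C^k\otimes\C^k$. The matrices $Q_x$ and $Z$ act on the first
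factor, and $\xi_x$ and $T_x$ act on the second.

\begin{cor}\label{c1}
Let $(sQ)_x=\sum_ys_{xy}Q_y$ and $m=\hat T_+-Z$. Then $F=\big\langle\cP\prod_xd_x^{\,W-k}\big\rangle_Q$, where
\begin{equation}\label{P}
d_x=\det\begin{pmatrix}Q_x&-Z\\\bar Z&(sQ)_x^*\end{pmatrix},\qquad
\cP=\det\begin{pmatrix}\partial\hat Q\partial^*&\partial\hat TE+m\\-(\partial\hat TE+m)^*&\sum_xQ_x^*\otimes C_x\end{pmatrix}
\end{equation}
are determinants of size $2k$ and $2k^2(L-1)$. Moreover, with $C$ depending only on $k$,
\begin{equation}\label{Pcrude}
|\cP|\le\exp\Big(CL+|Q|^2+\sum_x\Tr T_xg_x^{-1}T_x^*\Big).
\end{equation}
\end{cor}

\begin{proof}
Given $XV=VT$, block row $x$ of $X$ has the law of
\[
V_xT\Gamma_x^{-1}V^*\Sigma_x+G_x\Pi_x\Sigma_x^{1/2},
\]
where $\Pi_x$ projects onto the orthogonal complement of the range of $\Sigma_x^{1/2}V$. The conditional mean of $X$ is
$\hat T(I+E\partial)$ on $\mathcal H$ and zero on $\mathcal H^\perp$. The matrix $\Sigma_x^{1/2}\Pi_x\Sigma_x^{1/2}$ is
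$\partial^*C_x\partial$ on $\mathcal H$ and $\Sigma_x$ on $\mathcal H^\perp$. Use $\partial\oplus I$ as coordinates on the quotient and apply
Proposition \ref{p2}. The determinant factorizes, with $\mathcal H^\perp$ giving $\prod d_x^{\,W-k}$ and $\mathcal H$ giving $\cP$.

The value of $\cP$ does not depend on the coordinates used on $\mathcal H/\ker\partial$, so we may use orthonormal ones.
We have $\Tr\partial^*C_x\partial\le k$ on $\mathcal H$. Block row $x$ of the conditional mean has squared norm at most $\Tr T_xg_x^{-1}T_x^*$.
The matrix in $\cP$ then has trace norm at most $C\sum_x\big(1+|Q_x|+(\Tr T_xg_x^{-1}T_x^*)^{1/2}\big)$. Since $|\det B|\le e^{\|B\|_1}$,
(\ref{Pcrude}) follows.
\end{proof}

\section{Gaussian estimates}
In \S\S4--7 we assume $W/\sqrt N\to\infty$ and put $\epsilon=N^{-1/2}$. Thus
\[
L\epsilon=\sqrt{L/W}\to0,\qquad W\epsilon\to\infty,\qquad L\le\sqrt N=o(W).
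\]
A small number $\delta>0$ will be fixed. The constants $c,C>0$ do not depend on $L$, $W$ or $\delta$.

Laplace's method will be applied in dimension of order $L$, as was done for Hermitian band matrices in \cite{Sh,BE}.
The two propositions of this section allow this under the sole condition $L=o(W)$.

Let $u$ be a centred real Gaussian vector with at most $CL$ coordinates and covariance at most $(C/W)I$. Call a function $f$ on the ball
$|u|\le\delta$ \emph{negligible} if
\begin{equation}\label{negl}
|f-f_1-Wf_3|\le C\Big(L\epsilon+W\epsilon|u|^2+W\sum_iu_i^4\Big).
\end{equation}
Here $f_1$ is a linear form and $f_3$ a cubic form. Their coefficients are bounded by $C$, and each variable occurs in at most $C$ monomials
of $f_3$.

\begin{prop}\label{p3}
Fix $p>0$. If $\delta$ is small enough in terms of $p$ and $C$, then every negligible $f$ satisfies
$\langle1_{|u|\le\delta}(e^{p|f|}-1)\rangle\to0$.
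\end{prop}

\begin{proof}
Let $\chi$ be the nearest point map from $\mathbb R$ to $[-\delta,\delta]$. Define $h$ by $h''=12\chi^2$ and $h(0)=h'(0)=0$. Then $h$ is convex and
$\chi(t)^4\le h(t)\le\min(t^4,6\delta^2t^2)$. Put $\Upsilon=W\sum_i(\epsilon u_i^2+h(u_i))$. For fixed $p'$ the function $e^{p'\Upsilon}$ is convex. Its
average therefore increases if the $u_i$ are replaced by independent Gaussians of variance $C/W$. For small $\delta$ this gives
\[
1\le\langle e^{p'\Upsilon}\rangle\le\big(1+O(\epsilon+1/W)\big)^{CL}\to1 .
\]
We may suppose $f_1,f_3$ real. The function $\tilde f(u)=f_1(u)+Wf_3(\chi(u_1),\chi(u_2),\dots)$ is odd, so has mean zero. Its squared gradient is at most $C(L+W\Upsilon)$.
The Maurey--Pisier inequality \cite[Ch.~2]{Pi} states that
$\langle e^{\phi-\langle\phi\rangle}\rangle\le\langle e^{\pi^2|{\rm grad}\,\phi|^2/8}\rangle$ for a Lipschitz function $\phi$ of a standard Gaussian vector.
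Hence
\[
\langle\cosh4p\tilde f\rangle\le\langle e^{Cp^2(L/W+\Upsilon)}\rangle\to1 .
\]
It follows that $|\tilde f|+C\Upsilon\to0$ in probability and that $e^{p(|\tilde f|+C\Upsilon)}$ is bounded in $L^2$. On the ball,
$|f|\le|\tilde f|+C\Upsilon+CL\epsilon$.
\end{proof}

For families of $k\times k$ matrices we use the bilinear form $(a,b)=\sum_x\Tr a_xb_x$.

\begin{prop}\label{p4}
Let $B$ be real symmetric, with $c\le B\le C$ and $|B_{xy}|\le Ce^{-c|x-y|}$. Let the Hermitian matrices $\xi_1,\dots,\xi_{L-1}$ have density
proportional to $e^{-W(\xi,B\xi)}$. Let $\ell$ be a fixed real linear map into square matrices.

(i) $\max_x\|e^{\ell(\xi_x)}\cdots e^{\ell(\xi_1)}-I\|\to0$ in probability.

(ii) There is a random $\nu\ge1$, with $\limsup\langle e^{p\nu}\rangle<\infty$ for every $p$, such that for $|\xi|\le\delta$ and all matrices $\beta_x$,
\[
\max_x\big\|(e^{\ell(\xi_x)}+\beta_x)\cdots(e^{\ell(\xi_1)}+\beta_1)\big\|\le\exp\Big(C\nu+C\sum_y\|\beta_y\|\Big).
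\]
\end{prop}

\begin{proof}
Write $\xi=B'\eta$, where $B'=(2B)^{-1/2}$ and the coordinates of $\eta$ are independent with variance $1/W$.
Conjugating $B$ by ${\rm diag}(e^{tx})$ changes it by $O(t)$ in norm. By the holomorphic functional calculus, the entries of $B'$ therefore decay exponentially.
Put
\[
\alpha_y=\sum_xB'_{xy},\qquad\theta_x=\sum_{y\le x}(\xi_y-\alpha_y\eta_y),\qquad Y_x=I+\alpha_x\ell(\eta_x).
\]
The coefficient of $\eta_y$ in $\theta_x$ is $O(e^{-c|x-y|})$, so $|\theta|+|\eta|\le C|\xi|$. Since
$\xi_x=\alpha_x\eta_x+\theta_x-\theta_{x-1}$, for $|\xi|\le\delta$ we have
\begin{equation}\label{cob}
e^{\ell(\xi_x)}+\beta_x=e^{\ell(\theta_x)}(Y_x+\beta'_x)e^{-\ell(\theta_{x-1})},\qquad
\sum\|\beta'_x\|\le C\sum\|\beta_x\|+C|\xi|^2 .
\end{equation}
The outer factors telescope in the product.

The products $Y_x\cdots Y_y$ form a martingale in $x$, with $\langle|Y_x\cdots Y_y-I|^2\rangle\le CL/W$. Divide the indices into $\nu$
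successive stretches, ending a stretch when the product over it first differs from $I$ by more than $1/4$. By Doob's inequality and independence,
$\Pr(\nu>j)\le(CL/W)^j$. If $|\xi|\le\delta$, every product of consecutive $Y_x$ within a stretch has norm at most 3. Expanding in the $\beta'_x$, the perturbed product
over any part of a stretch has norm at most $3\prod(1+3\|\beta'_x\|)$. This proves (ii). Part (i) follows from (\ref{cob}) with $\beta=0$, Doob's inequality, and
$\langle|\xi|^2\rangle\to0$.
\end{proof}

\section{The saddle point}
Let $\zeta={\rm diag}(\zeta_1,\dots,\zeta_k)$, and put
\[
Z=z+\epsilon\zeta,\qquad T^+=\epsilon n,\qquad \tau_x=T_x-z=\epsilon\,r_x(\zeta+n)r_x^{-1},\qquad q=\sqrt{1-|z|^2}.
\]
The data $s,z,\zeta$ may vary with $N$, subject to (\ref{s}), $q\ge c$ and $|\zeta|\le C$. This will give the uniformity in Theorem \ref{t1}.

We begin with the quadratic forms that will appear. Let $(\nabla f)_x=f_{x+1}-f_x$. Then
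\[
1-s=\nabla^TA\nabla,\qquad A=\sum_{x<y}s_{xy}1_{[x,y)}1_{[x,y)}^T .
\]
By (\ref{s}), $A$ is banded, $c_0\le A\le C$ and $1+s\ge2c_0$. Put $A_2=A\nabla\nabla^TA$ and
\begin{align*}
H&=q^2(2A-A_2)+|z|^2A_2,\qquad M=1-s+\tfrac12q^2(1+s)^2,\\
H'&=q^2A-\tfrac12q^4A_2+\tfrac14q^6A\nabla(1+s)^2M^{-1}\nabla^TA .
\end{align*}
Direct calculation gives
\begin{equation}\label{HH}
\nabla^TH\nabla=(1-s)\big(q^2(1+s)+|z|^2(1-s)\big),\qquad \nabla^TH'\nabla=q^2M^{-1}\nabla^TH\nabla .
\end{equation}
As $\nabla$ is onto, $H$, $M$ and $H'$ all lie between $c$ and $C$. Their entries decay exponentially. On constants, which form the kernel of $\nabla$,
$M$ equals $2q^2$. Hence
\begin{equation}\label{dets}
\det M\det H'=2q^{2L}\det H .
\end{equation}

For the $Q_x$ we use polar coordinates and increments,
\[
Q_x=U_x(q+a_x),\qquad U_{x+1}=U_xe^{ib_x}.
\]
Here $U_x$ is unitary, and $a_x\ge-q$ and $b_x$ are Hermitian, with $\|b_x\|\le\pi$. With $dU_1$ the Haar probability measure,
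\[
\prod_{x\ge2}\frac{dP_x}{(\det P_x)^k}\prod_xdQ_x=\mathcal V_k(2q^L)^{k^2}J\,dU_1\,d\xi\,da\,db,\qquad
J=\prod j_0(\xi_x)\prod j_1(a_x)\prod j_2(b_x).
\]
The Jacobians $j_0,j_1,j_2$ are analytic and equal 1 at the origin. Also $j_0(\xi_x)\le e^{C|\xi_x|}$, $j_1$ is a polynomial, and $j_2\le1$.
Stirling's formula gives $\gamma_k(W)=(W/e)^{kW}(2\pi/W)^{k^2/2}(1+O(1/W))$. Proposition \ref{p1} and Corollary \ref{c1} now yield
\begin{equation}\label{main}
N^{-k}\rho_{(k)}=\frac{(1+o(1))|\Delta(\zeta)|^2}{\pi^{k(k+1)/2}\prod_{j<k}j!}
\int dn\int dU_1\,\frac1{\mathcal Z\cP_0}\int J\,\cI\,d\xi\,da\,db,
\end{equation}
where
\begin{gather}
\cI=e^{kN-WS-W\sum\Tr Q_x^*Q_x}\,\cP\prod_xd_x^{\,W-k},\qquad\cP_0=(L\det H)^{k^2},\notag\\
\mathcal Z=\int e^{-W[(\xi,H\xi)/2+(a,Ma)+(b,H'b)]}d\xi\,da\,db .\label{gauss}
\end{gather}
The last integral is over all Hermitian matrices, and has dimension $d=k^2(3L-2)$. To obtain the constant in (\ref{main}) we used the identity
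\[
\big[(W/2\pi)^{L/2}(W/\pi)^L\,2q^L\big]^{k^2}\mathcal Z\cP_0=(N/\pi)^{k^2},
\]
which follows from (\ref{dets}). In particular $(\mathcal Z\cP_0)^{-1}\le e^{CL}W^{d/2}$.

\begin{prop}\label{p5}
For fixed small $\delta$, the contribution to (\ref{main}) from outside the region
$|\xi|,|a|,|\tau|\le\delta$, $|b|\le\delta^2$ tends to zero.
\end{prop}

\begin{proof}
Let $\Psi=\sum_x\min(|\xi_x|^2,|\xi_x|)$. For $x<L$, write $\Gamma_x$ as a convex combination of the $P_y$ and of $(P_x+P_{x+1})/2$, the latter with weight $2c_0$.
Since $\log\det$ is concave and $s$ is doubly stochastic,
\[
\sum_x\log\det g_x\ge2c_0\sum_x\Tr\log\cosh(\xi_x/2)\ge c\Psi .
\]
Choose an orthonormal basis in which $T_x=Z+n_x$ with $n_x$ strictly upper triangular. Then $|\tau_x|^2=\epsilon^2|\zeta|^2+|n_x|^2$.
In this basis write $g_x^{-1}=BB^*$, where $B$ is upper triangular with positive diagonal and strictly upper part $B^+$. Then
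\[
\Tr T_xg_x^{-1}T_x^*=\sum_j|z_j|^2B_{jj}^2+|ZB^++n_xB|^2,\qquad \sum_jB_{jj}^2\ge k-\log\det g_x .
\]
Since $g_x\ge c_0$, we have $|B^+|\le C\min(1,|g_x-I|)$. So the sum over $x$ of $|B^+|^2$ is at most $C\Psi$. Also $|n_xB|^2\ge|n_x|^2/\|g_x\|$.
Keeping only a small multiple of $|ZB^++n_xB|^2$, and using $\min|z_j|^2\le1-c$, we obtain
\begin{equation}\label{Slow}
S\ge kL\min_j|z_j|^2+c\Psi+c\sum_x|n_x|^2/\|g_x\| .
\end{equation}

Next, Hadamard's inequality for the two block rows gives
\[
|d_x|^2\le\det(Q_xQ_x^*+Z\bar Z)\det\big((sQ)_x^*(sQ)_x+Z\bar Z\big).
\]
For $Y\ge0$ one has $\log\det Y\le\Tr(Y-I)-|Y^{1/2}-I|^2$. For the first factor, $|Y^{1/2}-I|^2\ge c|a_x|^2-C\epsilon^2$.
Moreover $|Q|^2-|sQ|^2\ge c|\nabla Q|^2$ and $|\nabla Q|^2+|a|^2\ge c|b|^2$. Therefore
\[
\sum_x\log|d_x|\le|Q|^2-kLq^2+CL\epsilon-c|a|^2-c|b|^2 .
\]
By (\ref{Pcrude}), $|\cP|\le e^{CL+|Q|^2+S}$. Combining these bounds,
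\[
|J\cI|\le e^{C\sqrt N-cW\mathcal E},\qquad \mathcal E=\Psi+|a|^2+|b|^2+\sum_x|n_x|^2/\|g_x\| .
\]
Outside the stated region $\mathcal E\ge c\delta^4$, and we use half of the exponent to extract this gain. With the other half, the $n$ integral is at most
$C(L\|g_1\|)^{k^2}\le e^{CL+C\Psi}$, because $|n_1|=\epsilon|n|$. The remaining integral is then at most $e^{CL}W^{-d/2}$.
The contribution is thus at most $e^{C\sqrt N-c\delta^4W}$, which tends to zero.
\end{proof}

In the remaining region we expand. Each term attached to a site $x$ is an analytic function of the variables $\xi,a,b$ within a bounded distance of $x$,
with uniform bounds on a fixed complex neighbourhood of zero. We write $|u|_x$ for the norm of these variables. The matrices $\tau_x$ and
$\zeta^{(x)}=U_x^*\zeta U_x$ are treated as parameters.

Let $\nabla t=\xi$. The product $r_{yx}^*r_{yx}$ is palindromic, so it equals $\exp(t_y-t_x+O(|u|_x^3))$. Up to third order terms it follows that
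$\sum\Tr(g_x-I)=(\xi,A\xi)$ and $\sum\Tr(g_x-I)^2=(\xi,A_2\xi)$. Hence
\[
\sum_x\big(\log\det g_x+|z|^2\Tr g_x^{-1}\big)=kL|z|^2+\tfrac12(\xi,H\xi)+S_3,
\]
where $S_3$ is a sum of local terms vanishing to third order. By the symmetry of $s$,
\[
\sum_x\Tr\tau_x(g_x^{-1}-I)=-\frac12\sum_{x,y}s_{xy}\Tr(\tau_x-\tau_y)(t_y-t_x)+O\Big(\sum_x|\tau_x||u|_x^2\Big).
\]
The first sum on the right is of the same order as the error, since $\tau_y=r_{yx}\tau_xr_{yx}^{-1}$. So (\ref{S2}) becomes
\begin{equation}\label{Sexp}
S=kL|z|^2+2L\epsilon\re(\bar z\Tr\zeta)+\tfrac12(\xi,H\xi)+S_3+\sum_x\Tr\tau_xg_x^{-1}\tau_x^*+O\Big(\sum_x|\tau_x||u|_x^2\Big).
\end{equation}

For the $Q_x$, put $\omega_x=(sQ)_x^*Q_x-q^2$ and $\Theta_x=z\bar\zeta+\bar z\zeta^{(x)}$. With $\nabla\phi=b$, the linear part of $\omega$ is
\[
\omega'=q(1+s)a+iq^2(1-s)\phi .
\]
From $d_x=\det\big((sQ)_x^*Q_x+\bar ZQ_x^{-1}ZQ_x\big)$ we find
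\begin{multline}\label{dexp}
\log d_x=\log\det(I+\omega_x)+2\epsilon\re(\bar z\Tr\zeta)-\epsilon\Tr\omega'_x\Theta_x\\
+\epsilon^2\Tr\big(\bar\zeta\zeta^{(x)}-\tfrac12\Theta_x^2\big)+O(\epsilon|u|_x^2+\epsilon^3).
\end{multline}
Furthermore
\begin{align}
\sum_x\big(\Tr Q_x^*Q_x-\log\det(I+\omega_x)\big)-kLq^2
&=(a,(1-s)a)+q^2(b,Ab)+\tfrac12(\omega',\omega')+S'_3\notag\\
&=(a+i\gamma,M(a+i\gamma))+(b,H'b)+S'_3 .\label{Qexp}
\end{align}
Here $S'_3$ is again a sum of local terms vanishing to third order, and $\gamma=\frac12q^3M^{-1}(1+s)\nabla^TAb$, so that $|\gamma|\le C|b|$.

With $Q_x^*$ read as $(q+a_x)U_x^*$, the function $J\cI$ is entire in the real coordinates of $a$. By Stokes' theorem we can move the ball $|a|\le\delta$ to
$\{a'-i\gamma:|a'|\le\delta\}$, at the cost of an integral over $\{a'-it\gamma:|a'|=\delta,\ 0\le t\le1\}$. On this set the real part of
(\ref{Qexp}) is at least $c\delta^2$, because $|b|\le\delta^2$. Also $|J\cP|\le e^{CL}$ there, since the blocks in $\cP$ are banded with bounded entries. So (\ref{Slow}) and (\ref{dexp})
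give $|J\cI|\le e^{C\sqrt N-c\delta^2W}$. The domain, including the range $|n|\le\delta/\epsilon$, has measure at most $N^C(C/L)^{d/2}$.
As $(CW/L)^{d/2}=e^{o(W)}$, this boundary term contributes $o(1)$ to (\ref{main}).

From now on $a=a'-i\gamma$, and $(\xi,a',b)$ has the Gaussian distribution defined by (\ref{gauss}). Let $\Omega$ be the event
$|\xi|,|a'|,|\tau|\le\delta$, $|b|\le\delta^2$. Proposition \ref{p3} applies to $u=(\xi,a',\gamma,b)$, which has norm at most $C\delta$ on $\Omega$.
We apply Proposition \ref{p4} to $\xi$ with $\ell(\xi_x)=\frac12\xi_x\oplus(-\frac12\xi_x)$, and this defines $\nu$. We also apply it to $b$ with $\ell(b_x)=-ib_x$. Thus
\begin{equation}\label{rnu}
\max_x\|r_x^{\pm1}\|\le e^{C\nu}\quad\text{on }\Omega,
\end{equation}
and, in probability for fixed $n$ and $U_1$,
\begin{equation}\label{prob}
|u|\to0,\qquad\max_x\big(\|r_x-I\|+\|U_x-U_1\|\big)\to0,\qquad W|\tau|^2-|\zeta|^2-|n|^2\to0 .
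\end{equation}
In particular $\Pr(\Omega)\to1$.

\section{The determinant $\cP$}
The matrix in $\cP$ contains a discrete Laplacian, whose inverse has norm of order $L^2$. It therefore cannot be expanded directly.

\begin{prop}\label{p6}
For fixed $n$ and $U_1$, $\cP/\cP_0\to1$ in probability. On $\Omega$,
\[
|\cP/\cP_0|\le\exp\big(|f|+C\nu+CL|\tau|^2\big),
\]
where $f$ is negligible and does not depend on $n$ or $U_1$.
\end{prop}

\begin{proof}
Put $K=\bigoplus_x(q+a_x)$, $\tilde\partial=\hat U_+^*\partial\hat U$ and $\tilde m=\hat U_+^*m\hat U_+$. In (\ref{P}) multiply the first block row by
$\hat U_+^*$ and the second block column by $\hat U_+$. Add the first column, times $zA/q$, to the second. Then subtract $\bar zA/q$ times the
first row from the second. The result is
\begin{equation}\label{P2}
\cP=\det\begin{pmatrix}\tilde\partial K\partial^*&Y_1\\-Y_2^*&\cK\end{pmatrix},\qquad
Y_1=\tilde\partial E_1+\tilde m,\quad Y_2=\partial E_2+m,
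\end{equation}
where
\begin{gather*}
E_1=\hat T\hat U^*E\hat U_++\frac zqK\partial^*A,\qquad E_2^*=E^*\hat T^*+\frac{\bar z}qA\tilde\partial K,\\
\cK=\sum_x\big((q+a_x)U_x^*\otimes C_x\big)\hat U_+-\frac zq(\partial\hat TE+m)^*A-\frac{\bar z}qAY_1 .
\end{gather*}
These matrices are banded. Apart from $\tilde m$, they involve the $U_x$ only through $U_x^*U_y$ with $|x-y|$ bounded. Since $\epsilon|\zeta|\le|\tau_x|$, the blocks of $m$ and $\tilde m$ are
$O(|\tau_{x+1}|)$.

At $\xi=0$, (\ref{EC}) gives $E=-\nabla^TA$ and $\sum_xC_x=2A-A_2$. So when $u$ and $\tau$ vanish we have
$E_1=E_2=0$ and $\cK=H/q$. On $\Omega$ it follows that
\[
|E_1|+|E_2|\le C(|u|+|\tau|),\qquad\|\cK^{-1}\|+\|K^{-1}\|\le C .
\]
Moreover $\cK-H/q$ is a local linear function of $u$, plus a matrix of trace norm $O(|u|^2+\sum|\tau_x|)$. Therefore
\begin{equation}\label{KK}
\det\cK\det K=(q\det H)^{k^2}\exp\big(f+O(|u|^2+\sqrt L\,|\tau|)\big),
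\end{equation}
with $f$ a linear form in $u$ with bounded coefficients. By (\ref{P2}), $\cP=\mathcal D\det\cK$, where
\[
\mathcal D=\det(\tilde\partial K\partial^*+Y_1\cK^{-1}Y_2^*).
\]

We first find the limit. Let $\sigma$ be the right inverse of $\partial$ with blocks $\sigma_{xy}=r_{x,y+1}1_{x>y}$. Then
\[
\mathcal D=\det\big(\tilde\partial(K+K')\partial^*\big),\qquad K'=(E_1+\hat U^*\sigma m\hat U_+)\cK^{-1}(E_2+\sigma m)^* .
\]
By (\ref{prob}), $|\sigma m|^2\le CL|\tau|^2$ with probability tending to one, and so $\|K'\|_1\to0$. Adjoining to $\partial$ the block row $f\mapsto f_1$ gives
a unipotent matrix, whose inverse has first block column $r=(I\otimes r_x)_x$. For $\tilde\partial$ the corresponding column is $\tilde r=(U_x^*U_1\otimes r_x)_x$. Jacobi's
formula for complementary minors gives
\[
\mathcal D=\det(K+K')\det\big(r^*(K+K')^{-1}\tilde r\big)=(1+o(1))(L/q)^{k^2}\det K
\]
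in probability. Together with (\ref{KK}) this proves the first claim.

For the bound we use the following consequence of the Cauchy--Binet formula. If $B_1$ and $B_2$ have $j$ rows, then $|\det B_1BB_2^*|$ is at most
$(\det B_1B_1^*\det B_2B_2^*)^{1/2}$ times the product of the $j$ largest singular values of $B$. Take
\[
B_1=(\tilde\partial,\ \lambda Y_1),\qquad B_2=(\partial,\ \lambda Y_2),\qquad B=K\oplus\lambda^{-2}\cK^{-1}.
\]
For a large constant $\lambda$ the relevant singular values are all but $k^2$ of those of $K$, so their product is at most $C|\det K|$. Next,
$B_2B_2^*\le\partial(I+CE_2E_2^*)\partial^*+\mu$, where $\mu$ is block diagonal with scalar blocks $\mu_x=C|\tau_{x+1}|^2$. The same inequality then gives
$\det B_2B_2^*\le e^{C|E_2|^2}\det(\partial\partial^*+\mu)$. The matrix $B_1$ is treated likewise, since $\mu$ commutes with $\hat U_+$. Thus
\begin{equation}\label{Db}
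|\mathcal D|\le C|\det K|\det(\partial\partial^*+\mu).
\end{equation}

The last determinant is that of the map $(f,h)\mapsto(f-\partial^*h,\ \partial f+\mu h)$. Eliminate $h_1,f_2,h_2,\dots,f_L$ in turn by means of
\[
h_x=e^{-\xi_x/2}(h_{x-1}-f_x),\qquad f_{x+1}=e^{\xi_x/2}f_x-\mu_xh_x,\qquad h_0=0 .
\]
This shows that it equals $|\det r_L|^k$ times the modulus of the determinant of the map $f_1\mapsto f_L-h_{L-1}$ on $\C^k\otimes\C^k$.
In the variables $(f_x,h_{x-1}/L)$, one step of the recursion has matrix $e^{\xi_x/2}\oplus e^{-\xi_x/2}+O(1/L+L\mu_x)$. By Proposition \ref{p4}(ii),
\[
\det(\partial\partial^*+\mu)\le L^{k^2}\exp(C\nu+CL|\tau|^2).
\]
Combining this with (\ref{KK}) and (\ref{Db}) completes the proof.
\end{proof}

\section{The bulk limit}
\begin{proof}[Proof of Theorem \ref{t1}]
After the shift of contour, the inner integral in (\ref{main}) divided by $\mathcal Z\cP_0$ is a Gaussian average $\langle1_\Omega\mathcal R\rangle$.
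We compute $\mathcal R$ from (\ref{Sexp})--(\ref{Qexp}). The constant terms cancel against $kN$, because $|z|^2+q^2=1$. The terms in $\re(\bar z\Tr\zeta)$ cancel each other.
The quantities $WS_3$, $WS'_3$, $\log J$ and $k\sum\log d_x$ are negligible. So is $W$ times the sum of the errors in (\ref{dexp}).

It remains to consider $W\epsilon(\omega',\Theta)$. We have $\omega'=q(1+s)a'+i\vartheta(s)(1-s)\phi$ for a bounded function $\vartheta$, and
\[
|(\vartheta(s)(1-s)\phi,\Theta)|\le C|\nabla\phi|\,|\nabla\Theta|\le C|b|^2 .
\]
So $W\epsilon(\omega',\Theta)$ differs by a negligible function from $\Lambda=W\epsilon q\,((1+s)a',\Theta)$. Thus, with $f$ negligible,
\begin{multline}\label{R}
\mathcal R=\frac{\cP}{\cP_0}\exp\Big(f-\Lambda+\frac1L\sum_x\Tr\big(\bar\zeta\zeta^{(x)}-\tfrac12\Theta_x^2\big)\\
-W\sum_x\Tr\tau_xg_x^{-1}\tau_x^*+O\big(W\sum_x|\tau_x||u|_x^2\big)\Big).
\end{multline}

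Given $b$ and $U_1$, the variable $\Lambda$ is a centred Gaussian, with variance at most $CW\epsilon^2L=C$. Since $M=2q^2$ on constants, the Hermitian matrix
$\mathcal G=2qW\epsilon\sum_xa'_x$ has density proportional to $e^{-\Tr\mathcal G^2/2}$. The conditional variance of $\Lambda-\Tr\mathcal G\Theta_1$ is at most
$C\max_x|\Theta_x-\Theta_1|^2$. Hence, by (\ref{prob}) and Propositions \ref{p3} and \ref{p6},
\begin{equation}\label{Rlim}
1_\Omega\mathcal R-\exp\big(-\Tr\mathcal G\Theta_1-\tfrac12\Tr\Theta_1^2+\Tr\bar\zeta U_1^*\zeta U_1-|\zeta|^2-|n|^2\big)\to0
\end{equation}
in probability, for fixed $n$ and $U_1$.

To integrate this we need a dominating function. On $\Omega$ the second line of (\ref{R}) is at most $-\frac12W|\tau|^2+CW\sum u_i^4$. The term
$CL|\tau|^2$ of Proposition \ref{p6} is eventually at most $\frac14W|\tau|^2$. By (\ref{rnu}), $W|\tau|^2\ge e^{-C\nu}|n|^2$, and so
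$e^{-W|\tau|^2/4}\le e^{C\nu}(1+|n|)^{-2k^2}$. Therefore
\[
1_\Omega|\mathcal R|\le(1+|n|)^{-2k^2}\,1_{|u|\le C\delta}\exp\big(\bar f+C\nu+|\Lambda|\big),
\]
where $\bar f$ is a sum of boundedly many moduli of negligible functions, not depending on $n$ or $U_1$. For small $\delta$ the random factor is bounded in $L^2$, by Propositions \ref{p3} and \ref{p4}.
We may thus average (\ref{Rlim}) and integrate it over $n$ and $U_1$.

The average over $\mathcal G$ cancels $e^{-\Tr\Theta_1^2/2}$, and the integral over $n$ gives $\pi^{k(k-1)/2}$. The Harish-Chandra--Itzykson--Zuber formula \cite{IZ} reads
\[
\int e^{\Tr\bar\zeta U^*\zeta U}dU=\prod_{j<k}j!\ \frac{\det[e^{\zeta_i\bar\zeta_j}]}{|\Delta(\zeta)|^2}.
\]
Substituting in (\ref{main}) gives $N^{-k}\rho_{(k)}=\pi^{-k}e^{-|\zeta|^2}\det[e^{\zeta_i\bar\zeta_j}]+o(1)$, which is (\ref{gin}).
\end{proof}

\section{Eigenvectors}
\begin{proof}[Proof of Theorem \ref{t2}(i)]
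Take $k=1$, fix $\eta>0$, and insert the indicator of $\max_x|P_x-1|>\eta$ in (\ref{KR}). It depends only on $\xi$, so the estimates and the shift of contour are unaffected.
By (\ref{prob}) it tends to zero in Gaussian probability. For fixed $\varrho<1$, the probability that the chosen eigenvalue has $|z|\le\varrho$ and
$\max_x|P_x-1|>\eta$ therefore tends to zero. By Theorem \ref{t1}, $\Pr(|z|\le\varrho)\to\varrho^2$. Now let $\varrho\to1$.
\end{proof}

For (ii) we show that a slow tilt of the eigenvector has little cost. Arguments of this Mermin--Wagner type underlie the Hermitian results
\cite{Sc,CPSS,CS,Dr}. Here the tilt can be made holomorphic, so that no estimate of $F$ is needed.

\begin{prop}\label{p7}
Let $p(z,t)$ be the joint density of the chosen eigenvalue and of $t_x=\log(|v_x|^2/|v_1|^2)$, $2\le x\le L$. Let $h_x=x-1$. For all $W,L\ge2$,
\[
\frac{d^2}{d\theta^2}\log p(z,t+\theta h)\ge-\kappa,\qquad\kappa=CN(1+|z|^2).
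\]
\end{prop}

\begin{proof}
By Proposition \ref{p1}, $p$ is a constant multiple of $p_v(zv)F\prod_x|v_x|^{2W}$, for any $v$ with the given ratios. It is positive, because some matrix in the support of $X$ has $z$ as a simple
eigenvalue with eigenvector $v$. For example, take $X-z$ to be $\hat r(s-1)\hat r^{-1}$ on $\mathcal H$ and the identity on $\mathcal H^\perp$.

It suffices to treat $\theta=0$. For complex $w$ near 0 put $v_x(w)=e^{wh_x}v_x$, so that $\theta=2\re w$. Let $e_x$ be the unit vector along $\Sigma_x^{1/2}v$.
Write block row $x$ of $X$ as $(G_x^\perp+y_xe_x^*)\Sigma_x^{1/2}$, where $G_x^\perp e_x=0$. The vectors $y_x$ are independent of $G^\perp$, with entries of variance $1/W$.
The equation $Xv(w)=zv(w)$ says that $y_x$ equals
\[
y_x(w)=\frac{zv_x(w)-G_x^\perp\Sigma_x^{1/2}v(w)}{e_x^*\Sigma_x^{1/2}v(w)} .
\]
Now $\det(X'-z)$ is, up to sign, the derivative of the characteristic polynomial at $z$, and so is a polynomial in $X$. Consequently
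\[
p(z,t+2h\re w)=\big\langle|\Psi(w)|^2e^{-\varphi(w)}\big\rangle_{G^\perp},\qquad\varphi(w)=W\sum_x|y_x(w)|^2,
\]
where $\Psi(w)$ is holomorphic and is a deterministic multiple of $\det(X'-z)$. We have
\[
\partial_w\partial_{\bar w}\big(|\Psi|^2e^{-\varphi}\big)=\big(|\Psi'-\Psi\partial_w\varphi|^2-|\Psi|^2\partial_w\partial_{\bar w}\varphi\big)e^{-\varphi}.
\]
Since $\varphi(0)$ is deterministic, the Cauchy--Schwarz inequality gives
\begin{equation}\label{curv}
\frac{d^2}{d\theta^2}\log p\,\Big|_{\theta=0}\ge-W\sum_x\frac{\langle|\Psi(0)|^2|y'_x(0)|^2\rangle}{\langle|\Psi(0)|^2\rangle}.
\end{equation}
Let $f_x$ be obtained from $e_x$ by multiplying block $y$ by $h_y-h_x$. Then
\[
y'_x(0)=-G_x^\perp f_x-(e_x^*f_x)y_x(0),\qquad|f_x|\le R,\qquad|y_x(0)|^2\le|z|^2/c_0 .
\]
Changing the Gaussian vector $G_x^\perp f_x$, with the independent remaining variables fixed, adds to $X$ a matrix of rank one with a fixed row space. So $\Psi(0)$ is an affine function of this vector.
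The weight $|\Psi(0)|^2$ therefore increases its mean square, which is at most $R^2$, by a factor of at most $1+1/W$.
Each ratio in (\ref{curv}) is thus at most $C(1+|z|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(ii)]
Condition on $z$ and on the line $t+\mathbb Rh$, and let $f$ be the conditional density of $\theta$. By Proposition \ref{p7},
$f(\theta+\theta')+f(\theta-\theta')\ge2f(\theta)e^{-\kappa\theta'^2/2}$. Integrating over $\theta'$ gives $f\le\sqrt{\kappa/2\pi}$.
By Schur's inequality $\langle|z|^2\rangle\le\langle|X|^2\rangle/N=1$, so $\langle\sqrt\kappa\rangle\le C\sqrt N$.

Along the line, $t_L$ changes at rate $L-1$. Its density is therefore at most $C\sqrt N/L=CW/\sqrt N$. Finally, along the line
\[
L^2\,{\rm var}(v)=\frac{d^2}{d\theta^2}\log\sum_xe^{t_x+\theta h_x},
\]
and the integral of the right hand side over $\theta\in\mathbb R$ is $L-1$. Hence $\langle{\rm var}(v)\rangle\le C\sqrt N/L=CW/\sqrt N$.
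\end{proof}

\end{document}
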